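# Double exponential stability of generic analytic elliptic equilibria is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a real-analytic Hamiltonian in $n\ge4$ degrees of freedom with an elliptic equilibrium whose quadratic part is indefinite. Let $T(r)$ be the time for which all orbits starting in the $r$-ball stay in the $2r$-ball. For almost every frequency vector and a generic Hamiltonian, we prove that
$$\liminf_{r\to0}\frac{\log\log\log T(r)}{\log(1/r)}=\frac2n .$$
We also prove that Lyapunov unstable equilibria are dense among all indefinite analytic elliptic equilibria, for the uniform norm on a fixed complex domain.

## 1. Introduction

Put $I_j=(z_j^2+z_{n+j}^2)/2$ and $\|z\|=\max_j(|z_j|^2+|z_{n+j}|^2)^{1/2}$. Fix $R_0>0$. Let $\mathcal H_\omega$ be the space of real Hamiltonians
$$H(z)=\omega\cdot I+O(\|z\|^3)$$
that are bounded and holomorphic on the complex ball $\|z\|<R_0$, with the uniform metric. Call $\omega$ *indefinite* if its components are nonzero and not all of one sign.

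For non-resonant $\omega$, the Birkhoff normal form is $\omega\cdot I+\frac12I\cdot QI+\cdots$, and $Q$ is called the *twist*. Let $T_H(r)$ be the supremum of the $T$ such that $\|z(0)\|\le r$ implies $\|z(t)\|\le2r$ for $|t|\le T$.

### Previous results

Double exponential stability was discovered by Morbidelli and Giorgilli [MG] for tori with convex twist; see Niederman [N] for equilibria. Bounemoura [B] replaced convexity by a generic condition on the Birkhoff series. The best known bound is due to Bounemoura, Fayad and Niederman [BFN]. If $\omega$ is Diophantine with exponent $\tau$, then for an open dense set of $H$,
$$T_H(r)\ge\exp\exp\big(cr^{-1/(\tau+1)}\big).$$
For almost every $\omega$ this gives any exponent below $1/n$.

Question 2 of [BFN] asks whether this bound is essentially optimal. Fayad and Krikorian [FK, §4.3] ask for analytic or Gevrey Diophantine equilibria with positive definite twist that are no more than doubly exponentially stable. They also ask for a proof that this behaviour is generic. Fayad and Sauzin [FS] constructed Gevrey examples for invariant tori, leaving both the analytic case and genericity open.

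Behind these questions lies Arnold's conjecture that generic indefinite equilibria are Lyapunov unstable when $n\ge3$. For smooth Hamiltonians see [D, KMV]. Fayad [F] gave the first non-resonant analytic examples. Fayad, Paradela, Saprykina and Seara [FPSS] proved that, for $n\ge5$, *locally integrable* analytic Hamiltonians can be approximated by unstable ones. Their density statement in the whole space depends on an announced theorem of Krikorian.

### New results

**Theorem A.** *Let $n\ge4$. For almost every indefinite $\omega$ there is a residual set of $H\in\mathcal H_\omega$ with the following properties.*

1. *For all small $r$, $\;T_H(r)\ge\exp\exp(r^{-2/n})$.*
2. *For every $S\ge1$ there are arbitrarily small $r$ and orbits satisfying*
$$\|z(0)\|<r,\qquad \|z(t)\|>Sr,\qquad 0<t<\exp\exp\big(r^{-2/n}\log(1/r)\big).$$

This gives the limit in the abstract. The double exponential is therefore optimal, and its exponent is twice the one previously known. Positive definiteness of $Q$ is an open condition. So Theorem A answers both parts of the Fayad–Krikorian question for $n\ge4$ and almost every indefinite frequency.

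**Theorem B.** *Let $n\ge4$, and let $\mathcal H$ be the union of the spaces $\mathcal H_\omega$ over all indefinite $\omega$. The Hamiltonians for which the origin is Lyapunov unstable are dense in $\mathcal H$.*

Arnold's conjecture itself is not proved here, and $n=3$ is not treated. The Hamiltonians built for Theorem B have frequencies with resonances of high order, whereas [FPSS] preserves the frequency.

### Method

Along a double resonance we find a horseshoe and steer the actions by choosing itineraries. This follows Moeckel [Mo] and Gelfreich–Turaev [GT]. From [GT] we also take the idea of approximating localized perturbations by analytic families. The horseshoe comes from the classical separatrix map (see [T]).

The main difficulty is that a localized analytic perturbation is doubly exponentially small, while the uncontrolled remainder of $H$ is only exponentially small. We cannot dominate that remainder. Instead we arrange that, at each action, one of two periodic itineraries has a non-resonant rotation vector. The remainder can be normalized away along that itinerary. The other itinerary then acts as a kick, and a Lyapunov function steers these kicks however unequal their Fourier components are.

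## 2. A normal form and the lower bound

Put $u_j,w_j=(z_j\pm iz_{n+j})/\sqrt2$, so that $I_j=u_jw_j$. For $k\in\mathbb Z^n$, let $|k|$ be the $\ell^1$ norm and let $\mathbf m_k=u^{k_+}w^{k_-}$.

Fix $B\ge1$ and $0<\beta\le10^{-3}$. For small $\rho$, set $R=\rho^\beta$ and
$$\mathcal D=\{|u_j|,|w_j|<R,\ |I_j|<B\rho\},\qquad \Delta=\{|u_j|,|w_j|<\sqrt{B\rho}\}.$$
A bounded holomorphic function on $\mathcal D$ has an expansion
$$f=\sum_k\mathbf m_kf_k(I),\qquad |f_k|\le R^{-|k|}|f|_{\mathcal D}\quad\text{for }|I_j|<B\rho. \tag{1}$$
To see the bound, average over the torus action and let $|u_j|$ or $|w_j|$ tend to $R$ with $I_j$ fixed.

Let $\omega$ be non-resonant. Finitely many Birkhoff steps give a fixed map $\Phi_0$ with $H\circ\Phi_0=h_0(I)+f$. Here $h_0$ is a polynomial, and $|f|_{2\mathcal D}$ is smaller than any prescribed power of $\rho$.

**Lemma 1.** *Let $\Lambda\subset\mathbb Z^n$ be a subgroup and let $1\le K\le\rho^{-1/n}$. Suppose that*
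$$|k\cdot\omega|\ge B'K\rho\qquad(k\notin\Lambda,\ |k|\le K), \tag{2}$$
*where $B'$ is large in terms of $B$ and $h_0$. Suppose that $|f|\le\varepsilon\le\rho^{100}$ on $\mathcal D^+=(1+1/K)\mathcal D$. Then there is a symplectic map $\Phi$ on $\mathcal D$, with $|\Phi-\mathrm{id}|\le\rho^{-5}\varepsilon$, such that on $\Delta$*
$$(h_0+f)\circ\Phi=Z+O(\rho^{K/3}),\qquad Z=h_0+\sum_{k\in\Lambda}\mathbf m_kg_k(I),$$
*and $R^{|k|}|g_k-f_k|\le\rho^{-10}\varepsilon^2$. The construction preserves reality and is holomorphic in $f$.*

*Proof.* On $\mathcal D^+$ we have $|k\cdot\nabla h_0|\ge\rho$ for the modes in (2). There are $O(\rho^{-1})$ such modes.

Make $\lceil K\rceil$ averaging steps on equally spaced dilates between $\mathcal D^+$ and $\mathcal D$. Consecutive boundaries are more than $\rho^2$ apart. At each step the Hamiltonian is $h_0+g+f'$, starting from $g=0$ and $f'=f$.

Let $f^\flat$ be the part of $f'$ with modes as in (2). Solve $\{h_0,\chi\}+f^\flat=0$, so that $|\chi|\le C\rho^{-2}|f'|$. Compose with the time-one map of $\chi$ and add $f'-f^\flat$ to $g$. By Cauchy's estimates, the new remainder is at most $C\rho^{-7}|f'|(|g|+|f'|)$.

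By induction $|g|\le C\rho^{-1}\varepsilon$. The first new remainder is at most $\rho^{-8}\varepsilon^2$, and each later step gains a factor $\rho$. With (1), this gives the estimate on $g_k-f_k$.

The modes of $g$ outside $\Lambda$ have $|k|>K$. On $\Delta$ they contribute at most $\sum_{|k|>K}(\sqrt{B\rho}/R)^{|k|}=O(\rho^{K/3})$. ∎

We write $Z=\sum_{k\in\Lambda}\mathbf m_kZ_k$ and $h=Z_0$.

*Proof of Theorem A(1).* We use two results of [BFN], with $m_0=\lfloor(n^2+4)/2\rfloor$.

- (Theorem C.) For an open dense set of $H$, the Birkhoff polynomial of degree $m_0$ is stably steep. This means that all nearby polynomials satisfy Nekhoroshev's steepness inequality at the origin, uniformly, with index $m_0-1$.
- (Theorem D.) Suppose $h$ is uniformly steep on scales up to order $r^2$, with uniform $C^2$ bounds. Suppose a perturbing Hamiltonian vector field has size $\varepsilon'$ on the complex $r$-ball, with $\varepsilon'$ below a fixed power of $r$. Then orbits starting in the real $r/2$-ball satisfy $|I(t)-I(0)|\le C\varepsilon'^b$ for $|t|\le\exp(\varepsilon'^{-b})$, where $b>0$ is fixed.

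Almost every $\omega$ satisfies $|k\cdot\omega|\ge c|k|^{1-n}\log^{-2}(2+|k|)$. Apply Lemma 1 with
$$\Lambda=0,\quad \rho=r^2,\quad B=100,\quad \varepsilon=\rho^{100+m_0},\quad K=c'\rho^{-1/n}\log^{-2/n}(1/\rho).$$
Then $h-h_0=O(\rho)$ in $C^{m_0+1}$ on $|I_j|\le50\rho$. At every such point, the terms of degrees $2$ to $m_0$ in the Taylor expansion of $h$ are close to the stably steep polynomial. At distance $\xi$ the Taylor remainder changes the gradient by $O(\xi^{m_0})$. Hence $h$ is uniformly steep.

Theorem D on the $4r$-ball now gives
$$\log\log T_H(r)\ge cK\log(1/\rho)\ge r^{-2/n}$$
for small $r$. ∎

## 3. A horseshoe along a double resonance

### 3.1 Conventions

From now on $M$ is a large parameter. A quantity is *tame* if it is at most $M^C$, and $a\preceq b$ means $|a|\le M^Cb$. A *tame neighbourhood* is a complex $M^{-C}$-neighbourhood. A function is tame if it is holomorphic and tamely bounded on such a neighbourhood of its real domain.

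The remainder will have size $\delta=M^{-N}$. **The exponent $N$ is chosen last, and no tame exponent depends on it.** The threshold for $M$ may depend on everything.

### 3.2 Choice of resonances

Assume that $\omega$ is indefinite and that $Q|_{\omega^\perp}$ is nondegenerate. The second condition is dense in $\mathcal H_\omega$.

Choose $v\in\omega^\perp$ with positive components and $v\cdot Qv\ne0$. Since $n\ge4$, there is a $Q$-nondegenerate plane $\Pi\subset\omega^\perp$ that is $Q$-orthogonal to $v$.

Let $e_2$ be a vertex of the polygon $\{e\in\Pi:|e|\le2\}$. An open set of lines through $e_2$ meets the polygon only at $e_2$. We can therefore choose $e_1\in\Pi$ with $|e_1|=1$, and $c_*>0$, such that
$$|ae_1+be_2|\ge2|b|+c_*|a|\qquad(a,b\in\mathbb R), \tag{3}$$
and such that the matrix $A=(e_a\cdot Qe_b)$ has $A_{11}$, $A_{12}$ and $\det A$ nonzero. Call $(v,e_1,e_2)$ a *frame*.

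**Lemma 2.** *For almost every $\omega$ the following holds. Fix a frame, $\beta$, $B'$, and any sufficiently small $\epsilon>0$. Then there are arbitrarily large $K$ and primitive lattices $\Lambda=\mathbb Zk_1+\mathbb Zk_2$ such that, with $\rho=K^{-n}$ and $\kappa=\epsilon K$, condition (2) holds and*
$$|k_a/\kappa-e_a|\le\beta,\qquad |k_a\cdot\omega|\le\beta\kappa\rho\qquad(a=1,2).$$

*Proof.* Let $g_K$ act by $K^{-1}$ on $\omega^\perp$ and by $K^{n-1}$ on $\mathbb R\omega$. By Moore's ergodicity theorem [Mr], almost every forward orbit of such a diagonal flow is dense in the space of unimodular lattices. Forward density is invariant under the stabilizer of the contracted hyperplane. By Fubini's theorem, $(g_K\mathbb Z^n)_{K\ge1}$ is therefore dense for almost every $\omega$.

Complete $\epsilon e_1,\epsilon e_2$ to a unimodular basis using vectors of equal length, orthogonal to $\Pi$ and to each other. Their length tends to infinity as $\epsilon\to0$. Take $g_K\mathbb Z^n$ close to this lattice, and let $k_1,k_2$ correspond to the first two basis vectors.

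If $|k|\le K$ and $|k\cdot\omega|<B'K\rho$, then $g_Kk$ is bounded independently of $\epsilon$. This forces $k\in\Lambda$. ∎

Complete $k_1,k_2$ to a basis $(k_j)$ of $\mathbb Z^n$ with entries polynomially bounded in $\kappa$. Put $m=n-2$. With $\varphi$ the angles conjugate to $I$, define
$$q_a=k_a\cdot\varphi,\qquad \theta_j=k_{j+2}\cdot\varphi,\qquad I=P_1k_1+P_2k_2+\sum_{j=1}^m J_jk_{j+2}.$$
A Hamiltonian with modes in $\Lambda$ is independent of $\theta\in\mathbb T^m$.

### 3.3 The horseshoe

Say that $Z(J,P,q)$ has a *horseshoe along* an arc $\Gamma\subset\mathbb R^m$ of tame length if the following three conditions hold.

**(H1)** A piece $\Sigma$ of the section $\{Z=0,\ q_2=0\}$ has coordinates $(\theta,J,x,y)$, with $J$ near $\Gamma$ and $|x|,|y|\le2$. Here $\theta$ may have been translated by a function of $(J,x,y)$. The coordinates, their inverse, and $1/\dot q_2$ are tame. Up to an exact form, the Liouville form is $J\cdot d\theta+s(J)\,x\,dy$.

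**(H2)** Tamely many balls of radius $M^{-C}$ cover $\Gamma$. Over the double of each ball, the first return map to $\Sigma$ has two branches $i=0,1$. For $|x|,|y'|\le1$ they are given by tame functions in cross form:
$$\theta'=\theta+a_i(J,x,y'),\quad J'=J,\quad x'=X_i(J,x,y'),\quad y=Y_i(J,x,y'). \tag{4}$$
The functions $X_i,Y_i$ and their derivatives in $x,y'$ are at most $1/100$. The ranges of $X_0$ and $X_1$ and the point $0$ are at mutual distance at least $M^{-C}$.

**(H3)** The corresponding orbit segments have tame duration. Along them, $Z$ and the derivative of its flow are tame. They come within $M^{-C}$ of $\Sigma$ only when leaving and arriving. On branch $i$, the angles $(q_1,q_2)$ increase by $2\pi(1,n_i)$, where $n_1=n_0+1$.

Suppose $Z$ is changed by at most $\varepsilon\le M^{-C}$ on a tame neighbourhood of these segments. By variation of constants, (4) changes by terms $\preceq\varepsilon$. The coordinates and Liouville form on the section stay the same, because we simply solve the new energy equation for $P_2$.

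Fix a frame and $S\ge1$. Take $B$ much larger than $S^2|v|$.

**Proposition 3.** *Let $\beta$ be small enough. Let $1/\beta\le\kappa\le1/\rho$, $\;|k_a/\kappa-e_a|\le\beta$ and $M=\rho^{-\kappa}$. Suppose that $Z=\sum_{k\in\Lambda}\mathbf m_kZ_k$ satisfies, for $|I_j|<B\rho/2$:*

- **(Z1)** *$|Z_k|\le\rho^{-\beta|k|}$;*
- **(Z2)** *$h/\rho=\omega\cdot I/\rho+O(\beta)$ and $k_a\cdot\nabla h/(\kappa\rho)=e_a\cdot QI/\rho+O(\beta)$.*

*Then the equations $h=0$, $\partial_Ph=0$ define in $\operatorname{span}(v,\omega,e_1,e_2)$ an arc*
$$I(s)=\rho(sv+O(\beta)),\qquad 1\le s\le4S^2.$$
*Suppose also that*

- **(Z3)** *$|Z_{k_a}(I(s))|\ge M^{-21\beta}$ for all $s$ and $a=1,2$.*

*Then, for small $\rho$ and after a $J$-dependent translation of $q$, the Hamiltonian $Z$ has a horseshoe. Its orbits over the point of $\Gamma$ with parameter $s$ satisfy $|I-I(s)|<M^{-1/5}$. All tame exponents depend only on $n$, the frame, $S$ and $\beta$.*

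*Proof.* In this proof $o(1)$ means uniformly small when $\beta$, and then $\rho$, are small.

The arc exists by the implicit function theorem. Indeed, the three linear forms in (Z2) vanish at $v$ and are independent on $\operatorname{span}(\omega,e_1,e_2)$.

*Rescaling.* Let $P^0(J)$ solve $\partial_Ph=0$, and put $h^0(J)=h(J,P^0(J))$. At $P=P^0(J)$, the modes $\pm k_a$ sum to $\mu_a(J)\cos(q_a+\psi_a(J))$. Remove the phases $\psi_a$ by a symplectic translation. Near the arc,
$$\mu_1=M^{-1/2+O(\beta)},\qquad \mu_2=M^{-1+O(\beta)},\qquad \nu:=\mu_2/\mu_1=M^{-1/2+O(\beta)}.$$
By Cauchy's estimates, the logarithmic derivatives of these two Fourier coefficients are at most $M^{O(\beta)}$.

By (Z1) and (3), all other modes involving $q_2$ sum to $o(\mu_2)$. The higher multiples of $k_1$ sum to $o(\mu_1)$. Set $P=P^0(J)+\sqrt{\mu_1}\,p/\kappa$. On any fixed bounded complex domain in $(p,q)$ we obtain
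$$\frac{Z-h^0}{\mu_1}=\tfrac12p\cdot Ap+\cos q_1+r_1(p,q_1)+\nu\big(\cos q_2+r_2(p,q)\big),\qquad r_1,r_2=o(1). \tag{5}$$
This holds holomorphically in $J$ on a tame neighbourhood of the arc.

*Splitting.* The model $\frac12p\cdot Ap+\cos q_1$ is a pendulum in $q_1$, with
$$\dot q_2=\Omega+b\dot q_1,\qquad b=A_{12}/A_{11}\ne0,\qquad \Omega=p_2\det A/A_{11}.$$
After adding $\nu\cos q_2$, the derivative of $p_2+(\nu/\Omega)\cos q_2$ is $-(\nu b/\Omega)\dot q_1\sin q_2$, to first order in $\nu$. So the Melnikov function of the upper separatrix is a sinusoid. Its amplitude is a nonzero multiple of
$$\Big|\int_{\mathbb R}\dot q_1(t)\,e^{ibq_1(t)}e^{i\Omega t}\,dt\Big|.$$
This integral is the Fourier transform of a nonzero, exponentially decaying function, so its zeros are isolated. Fix $\Omega$ outside these zeros and so large that $\dot q_2>0$ on the separatrix.

Let $E_*$ be the corresponding energy of the model. Move $I(s)$ by $O(\mu_1)$ within $\{\partial_Ph=0\}$ so that $-h^0/\mu_1=E_*+o(1)$. The $J$-projection of the resulting arc is $\Gamma$.

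*Separatrix map.* For fixed $J$, the return map to $q_2=0$ preserves area in $(q_1,p_1)$. It has a saddle with multiplier $\lambda>1$, close to that of the model.

Straighten the invariant curves of this saddle by symplectic shears. Linearize the dynamics on them by cotangent lifts of their Koenigs coordinates. Area preservation then gives the local form
$$(X,Y)\mapsto\big(X(\lambda^{-1}+O(XY)),\ Y(\lambda+O(XY))\big). \tag{6}$$
These coordinates depend holomorphically on the map and have uniform bounds.

A fixed iterate takes points $(X,Y)$ near a fundamental segment of the unstable axis around the loop, to points $(\bar X,\bar Y)$ near the stable axis. When $\nu=0$, the map is the time-$2\pi$ map of an autonomous system, so $(0,Y)\mapsto(c/Y,0)$ for some $c>0$. Put $E=XY$ and $\tau=\log Y$. Area preservation and the Melnikov formula give
$$\bar X\bar Y=E+\nu(\mathcal M(\tau)+o(1))+O(E^2+\nu|E|),\qquad \log(c/\bar X)=\tau+O(|E|+\nu),$$
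where $\mathcal M$ is a fixed nonzero sinusoid.

Now apply (6) a further $l=O(\log(1/\nu))$ times, and write $E=\nu e$. We get
$$e'=e+\mathcal M(\tau)+o(1),\qquad e'=\epsilon_l\exp(\tau'-\tau)(1+o(1)),\qquad \epsilon_l=\frac{c}{\nu\lambda^l}. \tag{7}$$

Let $\tau_0$ be a simple zero of $\mathcal M$. Choose small constants $\epsilon_*\ll\sigma_*\ll r_*\ll\log\lambda$, and put $x=e/\sigma_*$ and $y=(\tau-\tau_0)/r_*$. Locally in $J$, choose two consecutive values of $l$ with $\epsilon_l\in[\epsilon_*\lambda^{-4},\epsilon_*]$.

For complex $|x|,|y'|\le2$, system (7) has a unique solution with $\tau-\tau_0=O(\sigma_*)$. It satisfies
$$y=O(\sigma_*/r_*),\qquad x'=(\epsilon_l/\sigma_*)\exp(O(r_*)).$$
With Cauchy's estimates this gives (H2), with room to spare.

The intermediate iterates stay a fixed distance from the box in the $(q_1,p_1)$ cylinder. The rescaled return time is $O(\log M)$, so Gronwall's inequality gives tame derivatives for (5). Since $J$ is constant and $\theta$ is obtained by integration, (H3) follows.

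Finally, for a suitable $s(J)$, the form $P_1dq_1-s(J)x\,dy$ is closed on each fibre $J=\text{const}$. It therefore equals $F(J,x,y)\cdot dJ$ plus an exact form. Replacing $\theta$ by $\theta-F$ gives (H1). ∎

## 4. Steering

For each $J$, branch $i$ has a unique fixed point in $(x,y)$. Let $\alpha_i(J)$ be the value of $a_i$ there. We need the following non-resonance condition.

**(NR)** For each ball in (H2) and each $J\in\Gamma$ in that ball, at least one $i\in\{0,1\}$ satisfies
$$|e^{\sqrt{-1}\,k\cdot\alpha_i(J)}-1|\ge\gamma\qquad(k\in\mathbb Z^m,\ 0<|k|\le K_1).$$

Write $\zeta=(\theta,J)$, with $\theta$ lifted to $\mathbb R^m$, and use the norm
$$\|\zeta\|_*=\delta^{1/3}|\theta|+\delta^{-1/3}|J|.$$
An *unstable curve* is a graph $y\mapsto(\zeta(y),x(y))$ over $[-1,1]$, with $|x|\le1$ and both components $1$-Lipschitz. It is *at* $J^0$ if its $J$-component is within $\delta^{1/5}$ of $J^0$.

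**Proposition 4.** *Suppose $Z$ has a horseshoe along $\Gamma$, in tame symplectic coordinates on a region where $\|z\|^2\asymp\rho\ge1/M$. There is a tame $K_1$, depending only on the exponents of these data, with the following property.*

*Assume (NR) with $1/\gamma$ tame. Let $N$ be large, and fix any integer $d\ge2$. Then there are tamely many real polynomials $W_\nu=O(\|z\|^{2d})$ and a number $\eta>0$ such that*
$$\log(1/\eta)\ \text{is tame},\qquad \eta\sum_\nu\sup_{\|z\|<R_0}|W_\nu|\le e^{-M}.$$
*Let $|H-Z|\le\delta$ on the tame neighbourhood in (H3). Then for all $t$ in the cube $|t_\nu|\le\eta$, outside a set of relative measure $1/M$, the flow of $H+\sum t_\nu W_\nu$ has this property:*

*For any $J^0,J^1\in\Gamma$, every unstable curve at $J^0$ contains an arc that is carried onto an unstable curve at $J^1$ in time at most $\eta^{-4}$.*

The proof has six steps.

### Step 1. The polynomials

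For each ball in (H2) and each branch $j$, choose a cutoff $\chi(J,x,y)$ with tame Lipschitz constant. It equals $1$ at the arrival points of branch $j$ over a slightly larger ball. It vanishes near the arrival points of the other branch and near $x=0$.

Let $U$ run through the functions
$$\cos(l\theta_s),\quad \sin(l\theta_s),\qquad 1\le s\le m,\quad 1\le l\le m+1.$$
In a short flow box around $\Sigma$, multiply $\chi U$ by a cutoff in energy and by a bump of integral one in flow time. This gives tamely many functions $V_\nu$ on $\mathbb R^{2n}$ with tame Lipschitz norms.

Put $\phi=(\sum z_j^2/\rho)^d$, and define by convolution
$$W_\nu=\phi\cdot\Big[(V_\nu/\phi)*c_D\big(1-\textstyle\sum z_j^2\big)^D\Big].$$
Here $c_D$ normalizes Landau's kernel on the unit ball. The kernel has width $D^{-1/2}$ and Gaussian tails. These bounds persist, up to a constant factor, for $|\operatorname{Im}z|\le1/D$. So a sufficiently large tame integer $D$ gives:

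- $|W_\nu-V_\nu|$ is below a prescribed negative power of $M$ on the real region;
- $W_\nu$ is tame;
- $|W_\nu|\le e^{-M}$ on a tame neighbourhood of the orbit segments that avoid the flow box supporting $V_\nu$.

Set $\eta=e^{-MD}$ and $L=\lceil20MD\rceil$, so that $2^{-L}\le\eta^{13}$. On $\|z\|<R_0$ we have $|W_\nu|\preceq C^D\rho^{-d}$. This proves the norm bound.

The return maps of $H+\sum t_\nu W_\nu$ now have the form (4), up to errors $\preceq\delta$ on a tame neighbourhood.

### Step 2. Hyperbolic estimates

Compare two steps of the same branch, and put $d_*=\max(\|\Delta\zeta\|_*,|\Delta x|,|\Delta y'|)$. Cauchy's estimates and the choice of norm give
$$\|\Delta\zeta'-\Delta\zeta\|_*\le\delta^{1/4}d_*,\qquad |\Delta x'|,\ |\Delta y|\le d_*/40. \tag{8}$$

On an unstable curve, the equation for $y$ in terms of $y'$ is a contraction. By (8), each branch therefore maps an arc of the curve onto an unstable curve, expanding $y$ by at least $40$. After $L$ steps the slope of $\zeta$ is at most $2\delta^{1/4}$. So we may choose the itinerary freely, one step at a time, while $J$ remains in the ball.

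We also need a comparison estimate. Take two orbit segments with the same itinerary of tame length $\ell$. Fix an index $j_0$ and put $b_j=\max(2^{-j}|\Delta x_0|,\,2^{j-\ell}|\Delta y_\ell|)$. Then
$$\max(\|\Delta\zeta_j\|_*,|\Delta x_j|,|\Delta y_j|)\le w_j:=\max(b_j,\,b_{j_0},\,2\|\Delta\zeta_{j_0}\|_*). \tag{9}$$

To prove this, note that $w_{j+1}/w_j\in[1/2,2]$, and that $w_i\le w_j$ for $i$ between $j_0$ and $j$. If the weights vanish, add a small positive constant to them. Suppose the largest ratio of the left side of (9) to $w_j$ is $\Theta>1$.

It is not attained at $x_0$ or $y_\ell$. By (8), every other $x$ or $y$ has ratio at most $\Theta/10$. Every $\zeta_j$ has ratio at most $\frac12+2\ell\delta^{1/4}\Theta<\Theta$. This is a contradiction.

### Step 3. Reduction to two symplectic maps

Fix $J_*\in\Gamma$. Let $i$ be a branch satisfying (NR) at $J_*$, and let $j$ be the other branch.

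For a word $w$ of length $\ell\le5L$, define $P_w:\zeta_0\mapsto\zeta_\ell$ using the orbit with itinerary $w$ and boundary conditions $x_0=y_\ell=0$. Call this the *reference orbit*.

For $Z$, the equations for $(x,y)$ are a contraction, $J$ is constant, and $\theta$ is found by summation. The linearized system is triangular with tame inverse. By the implicit function theorem, $P_w$ exists on a tame neighbourhood and differs by $\preceq\delta$ from a $J$-dependent translation of $\theta$.

The return maps are exact symplectic, and $x\,dy$ vanishes on both $\{x=0\}$ and $\{y=0\}$. Hence $P_w$ is exact symplectic.

Let $o=i^{2L}$, and define
$$\mathsf a=P_o^{-1}P_{oi},\qquad \mathsf b=P_o^{-1}P_{ojo}.$$
Let $\pi(\zeta_0)=\zeta_L$ along the reference orbit of $o$. If an actual orbit has just followed $o$, define its *state* to be $\pi^{-1}$ of its $\zeta$-coordinate $L$ steps earlier.

**Claim.** Following a further $i$ changes the state by $\mathsf a$, and following a further $jo$ changes it by $\mathsf b$. In both cases the error is at most $\eta^{12}$.

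Let $w=oi$ or $ojo$. Start the reference orbit of $w$ at the old state $\hat\zeta$, and apply (9) three times.

1. Compare its first $2L$ steps with the reference orbit of $o$ having the same initial $\zeta$. At time $L$ it is within $2^{1-L}$ of $\pi(\hat\zeta)$.
2. Compare its last $2L$ steps with the reference orbit of $o$ having the same final $\zeta$. At time $\ell-L$ it is within $2^{1-L}$ of $\pi(P_o^{-1}P_w\hat\zeta)$.
3. Compare it with the actual orbit, taking $j_0=L$. At time $\ell-L$ they differ by at most $2^{2-L}$.

This proves the claim. All points of an unstable curve that has just followed $o$ have the same state up to $\eta^{12}$, because the curve contracts backwards. Applied to $Z$ and the fixed point of branch $i$, the claim also shows that the translation part of $\mathsf a$ is $\alpha_i(J)$, up to $\preceq\delta$.

### Step 4. Normalizing $\mathsf a$

We describe exact symplectic maps near translations by generating functions:
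$$J'=J+\partial_{\theta'}G(\theta',J),\qquad \theta=\theta'+\partial_JG(\theta',J). \tag{10}$$
Those of $\mathsf a$ and $\mathsf b$ are holomorphic on a strip $|\operatorname{Im}\theta'|<\sigma$. Here $1/\sigma$ is tame and independent of $K_1$ and $\gamma$.

Require $K_1\ge ML/\sigma$. Choose $\varrho=M^{-C}$ so small that, on the complex ball $|J-J_*|<2\varrho$, the divisors in (NR) are at least $\gamma/2$. We also require the imaginary parts of the translations to be at most $\sigma/(100L)$ there.

Write the generating function of $\mathsf a$ as a function of $J$ plus a remainder $g\preceq\delta$. Absorb the mean of $g$ into the first term. Remove the modes $0<|k|\le K_1$ by solving the difference equation $\chi(\theta+\alpha)-\chi(\theta)=\pm g_{\le K_1}$ and conjugating by the map generated by $\chi$. Shrink the strip and the ball by $1/(2L)$ of their initial sizes. The new remainder is
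$$\preceq |g|^2+e^{-K_1\sigma/(10L)}|g|,$$
and so is at most $|g|/2$. The total change of the translation is $\preceq\delta$, so the divisor bounds persist.

After $L$ such steps we have an exact symplectic $\Psi$, with $|\Psi-\mathrm{id}|\preceq\delta$, such that on $|J-J_*|<\varrho$
$$\Psi^{-1}\mathsf a\Psi(\theta,J)=(\theta+\tilde\alpha(J),J)+O(\eta^{12}). \tag{11}$$
The construction is holomorphic in the initial remainder, on a ball of radius at least $\delta$ about it. By Cauchy's estimate, the derivative of $\Psi$ with respect to that remainder is tame.

From now on states are written in these coordinates, and $G$ denotes the generating function of $\Psi^{-1}\mathsf b\Psi$.

### Step 5. The kicks do not vanish

Let $\mathbf e_s$ be the standard basis of $\mathbb Z^m$. We show that, outside a set of parameters of relative measure $O(\eta^2)$,
$$\max_{1\le l\le m+1}|\hat G(l\mathbf e_s;J)|\ge\eta^2\qquad\text{for all }s\text{ and all real }J\text{ with }|J-J_*|\le\varrho/2. \tag{12}$$

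Vary only the parameters attached to the present ball and to branch $j$. The first variation of the action shows that the $t_\nu$-derivative of the generating function of $P_w$ is $-\int W_\nu\,dt$ along the reference orbit. Such derivatives add under composition.

The reference orbits of $o$ and $oi$ avoid the relevant flow box. So the derivatives of $P_o$, $\mathsf a$ and $\Psi$ are $\preceq e^{-M}$. The reference orbit of $ojo$ crosses the box exactly once. Hence, up to an additive constant,
$$\partial_{t_\nu}G=-U(\theta'+\psi(J))+o(1)$$
uniformly, where the translation $\psi(J)$ is determined by $Z$.

For fixed $J$, the map from these $2m(m+1)$ real parameters to the $m(m+1)$ complex coefficients $\hat G(l\mathbf e_s;J)$ is therefore uniformly bi-Lipschitz. For fixed $s$, the relative measure on which all $m+1$ coefficients are at most $2\eta^2$ is $O(\eta^{2m+2})$.

These coefficients are $1$-Lipschitz in $J$. Summing over an $\eta^2$-net, which has $O(\eta^{-2m})$ points, proves (12).

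Impose (12) at every point $J_*$ of a $\varrho/100$-net of $\Gamma$. The excluded relative measure is $\preceq\eta^2$, hence less than $1/M$.

### Step 6. Choosing the itinerary

Choose a tame $K_0$, independent of $K_1$ and $\gamma$, such that the Fourier tail of $\partial_{\theta'}G$ beyond $K_0$ is at most $\eta^{10}$. Group the remaining modes by direction:
$$\partial_{\theta'}G=\sum_{k\in\mathcal P}k\,b_k(\theta',J)+O(\eta^{10}).$$
Here $\mathcal P$ contains one primitive vector from each pair $\pm k$ with $|k|\le K_0$. Each $b_k$ is a real trigonometric polynomial in $k\cdot\theta'$ with mean zero. Put $A_k=\sup_{\theta'}|b_k|$. Then $A_k\preceq\delta$, and $A_{\mathbf e_s}\ge\eta^2$ by (12).

We use two elementary facts.

**(a)** If $\phi$ is a real trigonometric polynomial of degree at most $K_0$ and mean zero, then $\phi\le-M^{-C}\sum|\hat\phi_k|$ on some ball of radius $r_0=M^{-C}$.

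Indeed, $\sum|\hat\phi_k|\preceq\sup|\phi|$. Bernstein's inequality gives $|\nabla\phi|\preceq\sup|\phi|$, and hence $\sup|\phi|\preceq\int|\phi|$. Since the mean is zero, $\int|\phi|\preceq-\min\phi$. The gradient bound then gives the ball.

**(b)** For a suitable tame $K_1$, a tame number of iterates of translation by $\tilde\alpha(J)$ meets every ball of radius $r_0/2$.

To see this, average $\prod_s\cos^{2q}((\theta_s-\theta_s^0)/2)$ along the orbit, with $q=\lceil M/r_0^2\rceil$ and $K_1\ge mq$. Its mean is at least $(2q+1)^{-m}$, and it is at most $e^{-cM}$ outside the ball. By (NR), its average over $p$ iterates differs from its mean by $\preceq1/(\gamma p)$. This completes the choice of $K_1$.

A *stage* consists of following the word $i^pjo$, with $p$ tame. By Step 3, (11) and (b), we can choose $p$ so that $\theta'$ lies in any prescribed ball of radius $r_0$. The action of the state then changes by
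$$\sum_k k\,b_k(\theta',J)+O(\eta^{10}).$$

We show how to move in the direction $\mathbf e=\pm\mathbf e_s$, choosing the signs in $\mathcal P$ so that $\mathbf e\in\mathcal P$. Let $\xi_k$ be the sum of the values of $b_k$ over the stages performed so far. Define
$$F=-\eta^{-3}\xi_{\mathbf e}+\sum_{k\ne\mathbf e}\cosh(\xi_k/\sqrt\delta).$$
In one stage, $F$ increases by at most
$$\phi(\theta')+\sum_{k\ne\mathbf e}\cosh(\xi_k/\sqrt\delta)\frac{A_k^2}{\delta},\qquad \phi=\sum_k\frac{\partial F}{\partial\xi_k}\,b_k.$$
The $b_k$ have disjoint Fourier supports. By (a), we can choose the stage so that
$$\phi(\theta')\le-M^{-C}\Big(\eta^{-1}+\sum_{k\ne\mathbf e}|\sinh(\xi_k/\sqrt\delta)|\frac{A_k}{\sqrt\delta}\Big).$$
Since $\cosh\le1+|\sinh|$ and $A_k/\sqrt\delta\preceq\sqrt\delta$, this absorbs the quadratic terms. So $F$ decreases by at least $1$ at each stage.

After $\ell$ stages we therefore have
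$$\xi_{\mathbf e}\ge\eta^3(\ell-\#\mathcal P).$$
As long as $\xi_{\mathbf e}\le1$, we also have, for $k\ne\mathbf e$,
$$|\xi_k|\le\sqrt\delta\,\log\big(2\eta^{-3}+2\#\mathcal P\big)\preceq\sqrt\delta.$$

Each increment is $\preceq\delta$. In at most $2\eta^{-3}$ stages we can thus follow any segment parallel to $\mathbf e$ inside $|J-J_*|\le\varrho/4$, with error $\preceq\sqrt\delta$. The neglected errors total $O(\eta^7)$. The actual action differs from that of the state by $\preceq\delta$, so the orbit stays in the required domain.

Join $J^0$ to $J^1$ by tamely many such segments, using the balls around the net points. On changing balls, follow the new word $o$ to define a new state. This moves $J$ by $\preceq\delta$. The total time is $\preceq\eta^{-3}$, hence at most $\eta^{-4}$. Proposition 4 is proved. ∎

## 5. Arranging non-resonance

**Lemma 5.** *Let $Z_c$ be a tame family of Hamiltonians that continue the same horseshoe, with $c$ in a ball of fixed dimension and radius at least $M^{-C}$. Suppose that, for every $c$ and every $J\in\Gamma$, the derivative of $c\mapsto(\alpha_0(J),\alpha_1(J))$ has a tame right inverse. Then for each tame $K_1$ there is $\gamma=M^{-C'}$ such that (NR) holds outside a set of $c$ of relative measure $1/M$.*

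*Proof.* Fix $J$. Cover the parameter ball by tamely many small balls on which $(\alpha_0,\alpha_1)$ are part of a tame coordinate system. Failure of (NR) at $J$, with $2\gamma$ in place of $\gamma$, confines each of $\alpha_0$ and $\alpha_1$ to slabs of total measure $\preceq\gamma$. So it has relative measure $\preceq\gamma^2$.

By the tame Lipschitz bounds in $J$, it suffices to test a net of $\preceq1/\gamma$ points on the arc $\Gamma$. The total excluded measure is $\preceq\gamma$. ∎

The next lemma verifies the hypothesis of Lemma 5 for the horseshoe of Proposition 3. Write $\Lambda_0=\{k\in\Lambda:|k|\le C_1\kappa\}$. Its cardinality is bounded in terms of $C_1$.

**Lemma 6.** *There are constants $C_1,d_1$ with the following property. At each $I_*=I(s)$, suppose one can prescribe the $d_1$-jets of the functions $R^{|k|}\dot Z_k$, $k\in\Lambda_0$, in the variable $I/\rho$, subject to reality. Here $\dot Z$ is the variation of $Z_c$ in a parameter direction. Suppose that jets of size one are realized by tame directions, with all the functions $R^{|k|}\dot Z_k$, $k\in\Lambda$, bounded by a constant. Then the derivative in Lemma 5 has a tame right inverse.*

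*Proof.* Take a unit vector $b\in\mathbb R^m$, and replace $P_a$ by $P_a+t\,b\cdot J$ in $Z_c$. The change of variables
$$\tilde P_a=P_a+t\,b\cdot J,\qquad \tilde\theta=\theta-tbq_a$$
is symplectic on the universal cover and undoes this replacement. By (H3), the variation $V=(b\cdot J)\partial_{P_a}Z_c$ therefore changes $(\alpha_0,\alpha_1)$ at the rate
$$2\pi(b,b)\quad\text{if }a=1,\qquad 2\pi\big(n_0b,(n_0+1)b\big)\quad\text{if }a=2.$$
These rates span $\mathbb R^{2m}$, with a tame inverse.

Choose $\dot Z$ to match the $d_1$-jets of $V$ in the modes $\Lambda_0$. Near $I_*$ we have $R^{|k|}|V_k|\le M(1+|k|)$. On a tame neighbourhood of the orbits, $|I-I_*|/\rho\le M^{-1/6}$. There,
$$|\dot Z-V|\le CM^3\big(M^{-d_1/6}+M^{-C_1/3}\big).$$
The first term bounds the Taylor remainders and the second bounds the omitted modes.

The derivative of $\alpha_i$ with respect to the Hamiltonian has tame norm, with exponent independent of $C_1$ and $d_1$. So the error is negligible when these two constants are large. ∎

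## 6. Proof of Theorem A(2)

Fix $S$ and $r_1>0$. The set of $H$ having an orbit as in A(2) for some $r<r_1$ is open. By Baire's theorem, it suffices to prove that this set is dense.

Start with $H$ admitting a frame. Fix $B$ and $\beta$ as in Proposition 3, and fix $\Phi_0$ with $|f|_{2\mathcal D}\le\rho^{101}$. Take $K,\rho,\kappa,\Lambda$ from Lemma 2 and put $M=\rho^{-\kappa}$. The remainder in Lemma 1 is of order
$$\rho^{K/3}=M^{-1/(3\epsilon)}.$$
No tame exponent depends on $\epsilon$. So we can achieve any required $N$ by fixing $\epsilon$ small and then letting $K\to\infty$. Conditions (Z1) and (Z2) hold.

**Polynomial changes of the normal form.** Consider real functions
$$V_c=\sum_{k\in\Lambda_0}R^{-|k|}\mathbf m_k\,c_k(I/\rho).$$
Here the $c_k$ are polynomials of bounded degree, and $c_0$ vanishes to second order at $0$. Let $W_c$ be the Taylor polynomial of $V_c\circ\Phi_0^{-1}$ of degree $\lceil2C_1\kappa\rceil$. Then $W_c=O(\|z\|^3)$.

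The map $\Phi_0$ is fixed and $\kappa\to\infty$. Cauchy's estimates on a fixed ball therefore give
$$\sup_{\|z\|<R_0}|W_c|\le M^{2\beta C_1}|c|,\qquad |W_c\circ\Phi_0-V_c|_{\mathcal D^+}\le\rho^{100}|c|. \tag{13}$$
Also $|V_c|_{\mathcal D^+}\le C|c|$, because $C_1\kappa\le K$.

Apply Lemma 1 to $H+W_c$ for complex $|c|\le\rho^{101}$. Cauchy's estimate in $c$ gives, on the half-size ball,
$$R^{|k|}\dot Z_k=\dot c_k(I/\rho)+O(\rho^{50}|\dot c|)\qquad(k\in\Lambda), \tag{14}$$
where $\dot c_k=0$ outside $\Lambda_0$.

**First perturbation: the horseshoe.** Take $C_1=3$. Vary only the two complex constants $c_{k_1},c_{k_2}$ and their conjugates, in discs of radius $\vartheta=M^{-7\beta}$. By (13), this perturbation tends to zero.

By (14), the map $c\mapsto\big(R^{|k_a|}Z_{k_a}(I(s))\big)_{a=1,2}$ has derivative $\mathrm{id}+o(1)$. The dependence of the arc on $c$ contributes only $o(1)$. The map is also $1$-Lipschitz in $s$.

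For fixed $s$, one of its two components is at most $2\vartheta^3$ on a set of relative measure $O(\vartheta^4)$. Summing over a $\vartheta^3$-net in $s$ excludes relative measure $O(\vartheta)$. So some $c$ gives (Z3), and Proposition 3 gives a horseshoe.

**Second perturbation: non-resonance.** Take $C_1,d_1$ from Lemma 6 and allow degree $d_1+2$. The $d_1$-jets of the $c_k$ at $I_*/\rho$ can then be prescribed with bounded coefficients. For $c_0$, use multiples of $(\sum I_j/\rho)^2$. By (14), Lemma 6 applies.

Take $|c|\le M^{-C}$, with $C$ so large that the horseshoe persists and the perturbation in (13) tends to zero. Lemma 5 gives a parameter satisfying (NR), with the $K_1$ required by Proposition 4.

**Third perturbation: steering.** Apply Proposition 4 with $d=2$, in the resulting normal form coordinates. After a further perturbation of norm at most $e^{-M}$, an orbit travels from $I=\rho(v+O(\beta))$ to $I=\rho(4S^2v+O(\beta))$.

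Put $r^2=3\rho\max_jv_j$. This orbit starts in the $r$-ball and ends outside the $Sr$-ball. Its travel time $t\le\eta^{-4}$ satisfies
$$\log\log t\le C\log M=C\epsilon\,\rho^{-1/n}\log(1/\rho).$$
The constant $C$ is independent of $\epsilon$. For small $\epsilon$, the right side is less than $r^{-2/n}\log(1/r)$.

All three perturbations preserve $\omega$ and tend to zero as $K\to\infty$. This proves density, and with it Theorem A. ∎

## 7. Proof of Theorem B

After a small perturbation, $\omega$ satisfies Lemma 2 and $H$ admits a frame. Take $S=1$ and the corresponding $\beta$. Use Lemma 2 once, with $K$ very large, to choose $k_1,k_2$ and $\kappa\ge1/\beta$.

Move $\omega$ to a nearby vector whose resonance lattice is exactly $\Lambda$. The required displacement, and the resulting change of $Q$, tend to zero as $K\to\infty$. From now on $\Lambda$ and $\kappa$ are fixed. We use all the scales
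$$\rho_j=2^{-j},\qquad M_j=\rho_j^{-\kappa},\qquad \delta_j=M_j^{-N}.$$

The resonant Birkhoff normal form gives $H\circ\Phi_0=Z+O(\|z\|^{2d})$, where $Z$ is a polynomial with modes in $\Lambda$. The order $2d$ can be as large as we wish, and it does not affect the tame exponents. We take $d>\kappa N$.

Any small change of the polynomial $Z$ is realized by a small polynomial change of $H$: compose with $\Phi_0^{-1}$ and truncate. In particular, we may assume $Z_{k_1}(0)Z_{k_2}(0)\ne0$.

Conditions (Z1)–(Z3) then hold at all small scales. Proposition 3 gives horseshoes along arcs $\Gamma_j$. Its construction at a given $J$ does not involve $\rho$. So consecutive arcs overlap, and their section coordinates agree on the overlap.

**Non-resonance at all scales.** Consider the single finite-dimensional family
$$Z_c=Z+\Big(\sum_l I_l\Big)^{d_2}\sum_{k\in\Lambda_0}\mathbf m_kc_k(I),\qquad \deg c_k\le d_1,\quad |c|\le1.$$
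Choose $d_2$, independently of $N$, so large that the horseshoes persist at all small scales. We take $2d$ larger than the degrees of these added terms.

The factor $\sum I_l$ is comparable to $\rho_j$ on the $j$-th arc, so the hypothesis of Lemma 6 holds at each scale. Since $\sum1/M_j<\infty$, Lemma 5 and the Borel–Cantelli lemma show that almost every $c$ satisfies (NR) for all large $j$. Choose such a $c$ arbitrarily small and change $H$ accordingly.

**Steering at all scales.** Let $W_\nu^{(j)}=O(\|z\|^{2d})$ and $\eta_j$ be given by Proposition 4. Set
$$H'=H+\sum_{j\ge j_0}\sum_\nu t_\nu^{(j)}W_\nu^{(j)},$$
with independent parameters, uniformly distributed in $[-\eta_j,\eta_j]$.

The sum has norm at most $\sum_{j\ge j_0}e^{-M_j}$ and vanishes to order $2d$ at the origin. By Schwarz's lemma it is $O(\rho_j^d)=o(\delta_j)$ at scale $j$. The same is true with the $j$-th block removed.

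We can therefore apply Proposition 4 at scale $j$ with all other blocks fixed. Steering fails at that scale with probability at most $1/M_j$. For large $j_0$, some choice of parameters makes it work at every scale $j\ge j_0$.

Start with an unstable curve at any scale $j$ and steer it to $\Gamma_j\cap\Gamma_{j-1}$. By Step 2, its final $\zeta$-slope is at most $2\delta_j^{1/4}$. The norms $\|\cdot\|_*$ at consecutive scales differ by a bounded factor, so it is also an unstable curve for scale $j-1$. Continue in this way to scale $j_0$.

Thus orbits of $H'$ starting arbitrarily close to the origin reach a fixed distance, comparable to $\sqrt{\rho_{j_0}}$. The origin is Lyapunov unstable, and $H'$ is arbitrarily close to the original Hamiltonian. ∎
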